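\documentclass[12pt]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[left=2.8cm,right=2.8cm,top=2cm,bottom=2cm,includehead]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{colorlinks=true,linkcolor=blue,urlcolor=blue,citecolor=blue}

\newtheoremstyle{myplain}{}{}{\itshape}{}{\bfseries}{:}{.5em}{}
\theoremstyle{myplain}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{clm}{Claim}

\renewcommand{\L}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Q}{\mathsf{Q}}
\DeclareMathOperator{\bd}{bd}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Th}{Th}

\title{\normalsize\textbf{THE COLLAPSE OF THE QUANTIFIER HIERARCHY\\ IN O-MINIMAL GROUPS AND FIELDS}}
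\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-0.5in}

\begin{abstract}
Let $\R$ be an o-minimal expansion of an ordered group, for instance of a real closed field. We show that if the primitives of $\R$ other than the order are continuous functions, then every definable set is defined by an $\exists\forall\exists$-formula with parameters. For arbitrary primitives of arity at most $r$, we show that $2r+6$ blocks of quantifiers suffice and that $r$ blocks can be necessary. In particular, in a finite language the complete theory of $\R$ is axiomatized by sentences whose quantifier complexity is bounded in terms of the language alone. This is a positive counterpart to Rennet's theorem that the common theory of o-minimal fields has no recursive axiomatization. For expansions of fields by continuous functions which are polynomially bounded, or are exponentially bounded and have $\exp$ as a primitive, every definable open set is existentially definable.
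\end{abstract}

\section{Introduction}

Ax's work on finite fields \cite{Ax} delivers two things. One is a recursive set of axioms for their common theory. The other is control of the individual models. The complete theory of a pseudofinite field is determined by which one-variable integer polynomials have a root in it, and every formula is equivalent to a Boolean combination of existential formulas (see \cite{Kiefe}). So no statement about such a field needs many alternations of quantifiers.

It is natural to want both things for the class of o-minimal expansions of real closed fields in a given language $\L$. Schoutens \cite{Schoutens} proposed candidate axioms for their common theory, and Rennet \cite{Rennet} proved that no recursive list will do once $\L$ has a predicate or function symbol beyond those of ordered fields. We take up the second half of the problem. How complicated can the axioms and the definable sets of a single o-minimal structure be, measured in the language in which the structure is given?

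The definition of o-minimality gives no hint, since it restricts the shape of definable sets and says nothing about their definitions. Several fundamental examples are model complete, by the theorems of Tarski, Gabrielov \cite{Gab68} and Wilkie \cite{Wil96}, and Le Gal \cite{LeGal08} proved model completeness for suitable differential algebras of functions in polynomially bounded structures on $\RR$. The closest general result is Wilkie's \textit{theorem of the complement} \cite{Wil99}, which builds on work of Charbonnel \cite{Cha}; see also \cite{Max,KM,FS}. For an o-minimal expansion of the real field by smooth functions, it generates the definable sets from zero sets by unions, intersections, projections and topological closures. However, each closure costs two blocks of quantifiers, and the number of nested closures depends on the set. For Pfaffian functions, Gabrielov \cite{Gab03} avoided this nesting by means of his relative closure. To our knowledge, no bound on quantifier alternation was known for o-minimal structures in general, even for smooth expansions of the real field.

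We prove that there is an absolute bound. A formula is $\Sigma_k$ if it is in prenex form with at most $k$ alternating blocks of quantifiers, beginning with a possibly empty existential block; $\Pi_k$ is defined dually. A set is $\Sigma_k$ if it is defined by a $\Sigma_k$-formula \textit{with parameters}. We say that an ordered structure \textit{has continuous primitives} if its language consists of $<$, constants, and symbols for continuous total functions. There may be any number of these, of any arities.

\begin{thm}\label{thmMain}
Let $\R$ be an o-minimal expansion of an ordered group with continuous primitives. Then every definable set is $\Sigma_3$. Moreover, every formula is equivalent in $\R$ to a $\Sigma_5$-formula without parameters, and $\Th(\R)$ is axiomatized by $\Sigma_5$-sentences.
\end{thm}

For general languages the bound depends only on the arity.

\begin{thm}\label{thmArity}
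Let $\R$ be an o-minimal expansion of an ordered group. Suppose that each primitive other than $<$ is a continuous function, a relation of arity at most $r$, or a function of arity less than $r$. Then every definable set is $\Sigma_{2r+6}$. Moreover, every formula is equivalent in $\R$ to a $\Sigma_{2r+8}$-formula without parameters, and $\Th(\R)$ is axiomatized by $\Sigma_{2r+8}$-sentences.
\end{thm}

\begin{cor}
For each finite language $\L$ extending that of ordered groups there is $k$ such that the following hold for every o-minimal $\L$-structure $\R$ expanding an ordered group.
\begin{enumerate}[(1)]
\item Any $\L$-structure which satisfies the $\Sigma_k$-sentences true in $\R$ is elementarily equivalent to $\R$, and so is o-minimal.
\item Any embedding between models of $\Th(\R)$ which preserves $\Sigma_k$-formulas is elementary.
\item $\Th(\R)$ is computable from its $\Sigma_k$-fragment. If $\R$ is a computable structure, then its elementary diagram is computable from $0^{(k)}$.
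\end{enumerate}
\end{cor}

Part (1) strengthens, in this setting, the theorem of Knight, Pillay and Steinhorn \cite{KPS} that o-minimality is preserved under elementary equivalence. Bounds of this kind were known for trivial strongly minimal theories \cite{GHLLM}. For the role of bounded axiomatizability in descriptive set theory, see \cite{AGLRZ}.

Under a growth condition we get exactly the conclusion that holds for pseudofinite fields.

\begin{thm}\label{thmGrowth}
Let $\R$ be an o-minimal expansion of a real closed field with continuous primitives. Suppose that every definable function $R\to R$ is bounded above near $+\infty$ by a term with parameters. Then every definable open set is existential. Hence every definable set is a Boolean combination of existential sets.
\end{thm}

The growth condition holds if $\R$ is polynomially bounded, and also if $\R$ is exponentially bounded and $\exp$ is a primitive. By \cite{LMS}, it therefore holds for every expansion of the real exponential field by total Pfaffian functions. The word ``open'' cannot be dropped, as we note at the end of the paper.

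Finally, the linear dependence on $r$ in Theorem \ref{thmArity} is of the right order.

\begin{thm}\label{thmSharp}
There are sets $H_n\subseteq\RR^n$, for $n\geq2$, such that $(\RR,+,-,\times,0,1,<,(H_n)_{n\geq2})$ is o-minimal and has the following property. For each $n$, some subset of $\RR^2$ is definable from $H_n$ alone over the real field, but is not $\Sigma_{n-1}$ in the whole structure. In particular, the hierarchy need not collapse when the arities are unbounded.
\end{thm}

We do not know whether $\Sigma_3$ is optimal in Theorem \ref{thmMain}, or whether the group is needed. The simplified formula depends on $\Th(\R)$, so our results make no claim about ultraproducts of o-minimal structures.

The proof of Theorem \ref{thmMain} has two steps. First, every definable set with empty interior lies in an iterated limit of existential sets with empty interior. The use of such approximations comes from \cite{Wil99}; we use finite differences where that paper uses derivatives and Sard's theorem. Second, a dimension count on finite configurations of points replaces any number of nested limits by a single one. Section 2 collects the tools, Section 3 proves Theorem \ref{thmMain}, Section 4 proves Theorems \ref{thmArity} and \ref{thmGrowth} and the Corollary, and Section 5 proves Theorem \ref{thmSharp}.

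\section{Preliminaries}

Until Section 5, $\R$ is an o-minimal expansion of a non-trivial ordered group $(R,+,-,0,<)$, and ``definable'' allows parameters. We use the following standard facts from \cite[Chapters 3, 4 and 6]{VdD}: monotonicity, cell decomposition, uniform finiteness, definable choice, the fibre formula for dimension, and $\dim(\cl X\setminus X)<\dim X$ for non-empty $X$. We also use that a continuous definable function on a non-empty closed bounded set is uniformly continuous and attains its extrema.

\medskip
\noindent\textbf{Notation:} We write $|x|$ for the maximum norm, $\dist(x,X)$ for the corresponding distance, and $\bd X$ for the boundary of $X$. By convention $\dist(x,\emptyset)=+\infty$ and $\dim\emptyset=-\infty$. Subscripts denote fibres over the variables named: if $A$ is a set of triples $(x,y,u)$, then $A_u$ is a set of pairs $(x,y)$ and $A_{x,u}$ is a set of points $y$.

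\medskip
\noindent\textbf{Terminology:} A set $X\subseteq R^m$ is \textit{thin} if it is definable and $\dim X<m$, or equivalently if it is definable with empty interior. A property holds for \textit{almost all} $x$ if it holds outside a thin set.

\begin{lem}\label{lemDim}
Let $j\geq1$ and $d\geq 0$. If $X\subseteq R^l\times R^m$ is $\Sigma_j$, then so is $\{a\in R^l \mid \dim X_a\geq d\}$.
\end{lem}

\begin{proof}
We have $\dim X_a\geq d$ if and only if, for some coordinate projection $\pi:R^m\to R^d$, we have $\exists^\infty y_1\cdots\exists^\infty y_d\ (y\in\pi X_a)$. By uniform finiteness, each ``there exist infinitely many'' can be replaced by ``there exist at least $N$'' for a suitable $N$. This operation preserves $\Sigma_j$.
\end{proof}

The next lemma is the induction on the number of variables which underlies the complement theorems of \cite{Gab68,Wil99}.

\begin{lem}\label{lemGab}
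Let $\PP$ be a collection of definable sets which contains the quantifier-free definable sets and is closed under finite unions, finite intersections, products, permutations of coordinates and coordinate projections. If every thin set is contained in a thin member of $\PP$, then $\PP$ contains every definable set.
\end{lem}

\begin{proof}
By o-minimality, $\PP$ contains the definable subsets of $R$. Suppose it contains those of $R^n$. By cell decomposition, it will contain those of $R^{n+1}$ provided it contains the graph of each definable $\gamma:C\to R$ with $C\subseteq R^n$. We prove this by induction on $d=\dim C$. The case of finite $C$ is clear, so we may assume that $C$ is a cell and $d\geq1$.

Let $\pi$ be a coordinate projection mapping $C$ bijectively onto an open cell in $R^d$. Choose a thin $P\in\PP$ containing $\{(\pi x,\gamma(x))\mid x\in C\}$. Let $C_{i,l}$ be the set of $x\in C$ such that $P_{\pi x}$ has exactly $l$ elements and $\gamma(x)$ is the $i$-th of them. Finitely many of these sets cover $C$ up to a set of dimension less than $d$, to which the inner induction applies. Each $C_{i,l}$ is in $\PP$, being a definable subset of $R^n$. The graph of $\gamma$ over $C_{i,l}$ is defined by
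\[
x\in C_{i,l}\ \wedge\ \exists z_1<\cdots<z_l\ \Big(z=z_i\wedge\bigwedge_{h\leq l}(\pi x,z_h)\in P\Big),
\]
so it is in $\PP$ too.
\end{proof}

Parameters can be removed by guessing them and then checking the guess, as in the Karp--Lipton argument in complexity theory \cite{KL}.

\begin{lem}\label{lemPar}
Suppose that every definable set is $\Sigma_k$, where $k\geq1$. Let $T_0$ be the set of $\Sigma_{k+2}$-sentences true in $\R$. Then every formula is equivalent modulo $T_0$ to a $\Sigma_{k+2}$-formula, and $T_0$ axiomatizes $\Th(\R)$.
\end{lem}

\begin{proof}
All formulas here are without parameters. For each $\chi(x)$ we find a $\Pi_{k+1}$-formula $\beta(c)$ and a $\Sigma_k$-formula $\psi(x,c)$ such that $T_0$ proves
\[
\exists c\,\beta(c)\qquad\text{and}\qquad\forall c\,\forall x\,\big(\beta(c)\to(\chi(x)\leftrightarrow\psi(x,c))\big).
\]
We use induction on $\chi$. Atomic formulas, conjunctions (with disjoint tuples $c$) and existential quantifiers are immediate. For $\neg\chi$, the hypothesis gives a $\Sigma_k$-formula $\psi'(x,c,c')$ such that the $\Pi_{k+1}$-formula
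\[
\beta'(c'):=\forall x\,\forall c\,\big(\neg\psi(x,c)\leftrightarrow\psi'(x,c,c')\big)
\]
is realized in $\R$. Then $T_0$ proves $\exists c'\beta'(c')$, and the pair $\beta\wedge\beta'$, $\psi'$ works.

Thus $\chi$ is equivalent modulo $T_0$ to the $\Sigma_{k+2}$-formula $\exists c\,(\beta\wedge\psi)$. If $\chi$ is a sentence true in $\R$, then this equivalent sentence belongs to $T_0$.
\end{proof}

\begin{defn}
Let $\Q^\infty$ mean ``for all sufficiently large'', and let $\Q^0$ mean ``for all sufficiently small positive''. A \textbf{tail quantifier} $\Q u$, where $u=(u_1,\dots,u_k)$ and $k\geq0$, is a string $\Q_1u_1\cdots\Q_ku_k$ in which each $\Q_i$ is $\Q^0$ or $\Q^\infty$. The \textbf{limit} along $\Q u$ of a definable set $A\subseteq R^m\times R^k$ is
\[
\lim A:=\{x\in R^m\mid\forall\eta>0\ \Q u\ \dist(x,A_u)<\eta\}.
\]
\end{defn}

The limit is closed and definable. By o-minimality, tail quantifiers commute with all Boolean connectives. If $S$ is definable and $\Q u\,(u\in S)$, then $\dim S=k$. Consequently, a definable property which holds for almost all $u$ holds under $\Q u$. Every bounded definable function $f:R^k\to R$ \textit{converges along} $\Q u$: if $c=\sup\{a\mid\Q u\ f(u)>a\}$, then $\Q u\ |f(u)-c|<\eta$ for each $\eta>0$.

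\begin{lem}\label{lemZ}
Let $A\subseteq R^m\times R^k$ be thin, where $m\geq1$. For $N\geq0$, let $Z_N$ be the set of $(x_1,\dots,x_N)\in(R^m)^N$ such that
\[
\forall\eta>0\quad\dim\{u\in R^k\mid\dist(x_i,A_u)<\eta\text{ for all }i\leq N\}=k.
\]
Then $(\lim A)^N\subseteq Z_N$ and $\dim Z_N\leq k+N(m-1)$. In particular, $\lim A$ is thin.
\end{lem}

\begin{proof}
The inclusion follows from the remarks above. Let $W$ be the set of $u$ such that $A_u$ is thin. Its complement is thin, so $W$ meets every definable set of dimension $k$. Hence $Z_N$ lies in the closure of $\bigcup_{u\in W}(A_u)^N$, which has dimension at most $k+N(m-1)$. Taking $N=k+1$ gives $\dim\lim A<m$.
\end{proof}

\begin{lem}\label{lemLim}
Fix a tail quantifier $\Q u$.
\begin{enumerate}[(1)]
\item Let $Y\subseteq R^m\times R^k$ be definable. Every point outside the thin set $\lim(\bd Y)$ lies in an open box $B$ such that either $\Q u\,(B\subseteq Y_u)$ or $\Q u\,(B\cap Y_u=\emptyset)$.
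\item Let $A\subseteq(R^m\times R^l)\times R^k$ be definable. Then $(\lim A)_x=\lim(A_x)$ for almost all $x\in R^m$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The set $\lim(\bd Y)$ is thin by Lemma \ref{lemZ}. A point outside it lies in an open box $B$ such that, under $\Q u$, the set $B\times\{u\}$ misses $\bd Y$. Boxes are definably connected, so $B$ is then contained in $Y_u$ or disjoint from it. Finally, $\Q u$ commutes with disjunction.

(2) The inclusion $\supseteq$ always holds. Suppose that it is proper on a set with interior. By definable choice and cell decomposition, there are continuous definable functions $y(x)$ and $\eta(x)>0$ on an open box $B$ such that $(x,y(x))\in\lim A$ and $\Q u\ \dist(y(x),A_{x,u})\geq\eta(x)$. After shrinking $B$, there is an open box $B'\subseteq R^l$ such that
\[
y(x)\in B'\quad\text{and}\quad\Q u\,(A_{x,u}\cap B'=\emptyset)\qquad\text{for all }x\in B.
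\]
Apply (1) to $Y=\{(x,u)\mid A_{x,u}\cap B'\neq\emptyset\}$. It gives $x\in B$ and an open box $B_0\ni x$ with $\Q u\,(B_0\cap Y_u=\emptyset)$. So, under $\Q u$, the set $A_u$ misses the neighbourhood $B_0\times B'$ of $(x,y(x))$. This is a contradiction.
\end{proof}

Our last tool moves an existential quantifier past a tail quantifier.

\begin{lem}\label{lemSwap}
Let $Y\subseteq[-b,b]\times R^k$ be definable, with every $Y_u$ closed. Let $\Q u'$ be a copy of $\Q u$ in new variables. Then
\[
\exists y\ \Q u\ (y\in Y_u)\quad\Longleftrightarrow\quad\Q u\ \Q u'\ (Y_u\cap Y_{u'}\neq\emptyset).
\]
\end{lem}

\begin{proof}
The direction from left to right is clear. Suppose that the left side fails. By Lemma \ref{lemLim}(1), the set $L=\lim Y$ is contained in $\lim(\bd Y)$, so it is finite. Therefore $\Q u\,(Y_u\cap L=\emptyset)$.

Fix any $u$ with $Y_u\cap L=\emptyset$. Since $Y_u$ is closed, there is $\eta>0$ such that $\dist(y,L)\geq\eta$ for all $y\in Y_u$. If $\Q u'\,(Y_u\cap Y_{u'}\neq\emptyset)$, then we can definably choose a point $y(u')$ in this intersection. It converges along $\Q u'$ to a point which belongs to $L$ and has distance at least $\eta$ from $L$. This is absurd, so the right side fails.
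\end{proof}

\section{Proof of Theorem 1}

In this section $\R$ has continuous primitives. By Lemmas \ref{lemGab} and \ref{lemPar}, it is enough to put every thin set inside a thin $\Sigma_3$-set. We first put it inside a limit.

\begin{defn}
A definable set $K\subseteq R^m$ is \textbf{covered} if $K\subseteq\lim A$ for some thin existential set $A\subseteq R^m\times R^k$ and some tail quantifier $\Q u$.
\end{defn}

A finite union of covered sets is covered: concatenate the tail quantifiers and add dummy variables. The property is also preserved by changes of coordinates in $\mathrm{GL}_m(\mathbb{Z})$.

\begin{lem}\label{lemCovLim}
If $K\subseteq R^m\times R^l$ is covered, then so is its limit along any tail quantifier $\Q'v$ on $R^l$.
\end{lem}

\begin{proof}
Let $K\subseteq\lim A$ along $\Q u$, with $A$ thin and existential. By Lemma \ref{lemLim}(2), we have $K_v\subseteq\lim(A_v)$ for almost all $v$, and hence under $\Q'v$. So $\Q'v\,\dist(x,K_v)<\eta$ implies $\Q'v\,\Q u\,\dist(x,A_{v,u})<\eta$. Thus the limit of $K$ lies in the limit of $A$ along $\Q'v\,\Q u$.
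\end{proof}

\begin{defn}
A function $R^n\to R$ is \textbf{basic} if it is obtained from a continuous total function with existential graph by finitely many operations
\[
\varphi(x,t)\ \longmapsto\ \min_{|t|\leq|x_i|}\varphi(x,t)\qquad\text{or}\qquad\varphi(x,t)\ \longmapsto\ \max_{|t|\leq|x_i|}\varphi(x,t).
\]
Here $t$ is a single variable, and $x_i$ is one of the remaining variables.
\end{defn}

Basic functions are definable and continuous. If $\varphi$ and $\psi$ are basic and $v$ is a variable, then $\max(\varphi,\psi)$ and $v-\varphi$ are basic. To see this, rename the bound variables and move the operators to the front, as for prenex formulas.

\begin{lem}\label{lemNormal}
Every definable set has the form $\{x\mid\Q u\ \varphi(x,u)\leq0\}$, with $\Q u$ a tail quantifier and $\varphi$ basic.
\end{lem}

\begin{proof}
Terms with parameters are basic, and each atomic formula is a Boolean combination of conditions $\tau\leq0$ with $\tau$ a term. For conjunctions, concatenate the tail quantifiers and take the maximum of the two functions. The negation of $\Q u\ \varphi\leq0$ is equivalent to $\Q u\ \Q^0v\ (v-\varphi\leq0)$. Finally, if $y$ is a single variable, then by Lemma \ref{lemSwap} the condition $\exists y\ \Q u\ \varphi(x,y,u)\leq0$ is equivalent to
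\[
\Q^\infty b\ \Q u\ \Q u'\quad\min_{|y|\leq|b|}\max\big(\varphi(x,y,u),\varphi(x,y,u')\big)\leq0.\qedhere
\]
\end{proof}

\begin{lem}\label{lemMin}
The graph of every basic function is covered.
\end{lem}

\begin{proof}
An existential graph is thin, so it is covered with $k=0$. A change of sign turns maxima into minima. It therefore suffices to show that if $\varphi(x,t)$ is continuous and has a covered graph, then
\[
g(x)=\min_{|t|\leq|x_1|}\varphi(x,t)
\]
has a covered graph. Let $A$ be a thin existential set of tuples $(x,t,z,u)$ whose limit along $\Q u$ contains the graph $z=\varphi(x,t)$.

The graphs of the two functions $\varphi(x,v\pm x_1)$ are covered, by a change of coordinates. Applying Lemma \ref{lemCovLim} with $\Q^0v$, we see that the graphs of $\varphi(x,\pm x_1)$ are covered. It remains to cover the graph of $g$ over the open set
\[
U=\{x\mid g(x)<\varphi(x,x_1)\text{ and }g(x)<\varphi(x,-x_1)\}.
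\]
For this we use the existential set
\[
\Omega=\{(x,z,\delta,h,u)\mid\exists t\ [(x,t,z,u)\in A\ \wedge\ (x,t+\delta,z+h,u)\in A]\}.
\]
For almost all $(x,u)$, the plane set $A_{x,u}$ has dimension at most $1$. The fibre $\Omega_{x,u}\subseteq R^3$ is the image of $A_{x,u}\times A_{x,u}$ under $(t,z,t',z')\mapsto(z,t'-t,z'-z)$, so it then has dimension at most $2$. Hence $\Omega$ is thin.

\begin{clm}
For all $x\in U$, the point $(x,g(x))$ lies in the limit of $\Omega$ along $\Q^0\delta\ \Q^0h\ \Q u$.
\end{clm}

The limit is closed and $g$ is continuous, so it is enough to prove this for almost all $x\in U$. Thus we may assume that $A_x$ is thin and, by Lemma \ref{lemLim}(2), that $\psi(t):=\varphi(x,t)$ belongs to $\lim(A_{x,t})$ for all but finitely many $t$. Fix such an $x$, and fix $\eta>0$.

When $A_{x,t,u}$ is finite and non-empty, let $f(t,u)$ be the least of its points nearest to $\psi(t)$. Otherwise let $f(t,u)=0$. Put
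\[
Y=\{(t,u)\mid f(\cdot,u)\text{ is continuous at }t,\ \ f(t,u)\in A_{x,t,u},\ \ |f(t,u)-\psi(t)|<\eta\}.
\]
For almost all $(t,u)$, the set $A_{x,t,u}$ is finite and $f$ is continuous at $(t,u)$. So for all but finitely many $t$, the function $f(t,\cdot)$ converges to $\psi(t)$ along $\Q u$, and $\Q u\,(t\in Y_u)$. By Lemma \ref{lemLim}(1), there is a finite set $S$ such that each $t\notin S$ has this convergence property and also has a neighbourhood $I$ with $\Q u\,(I\subseteq Y_u)$.

Let $t_0$ be the largest point of $J=[-|x_1|,|x_1|]$ with $\psi(t_0)=g(x)$. It is interior to $J$ because $x\in U$. Let $\delta>0$ be so small that $[t_0-\delta,t_0+\delta]\subseteq J$ and $|\psi-g(x)|<\eta$ on this smaller interval. The function $D(t)=\psi(t+\delta)-\psi(t)$ satisfies
\[
D(t_0-\delta)\leq0<D(t_0).
\]
Let $t_1$ be its largest zero in $[t_0-\delta,t_0]$. By the monotonicity theorem, $D$ is strictly increasing on $[t_1,t_2]$ for some $t_2\in(t_1,t_0]$. Shrinking this interval, we may assume that $(t_1,t_2)$ and its translate by $\delta$ both miss $S$.

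Every sufficiently small $h>0$ equals $D(t_h)$ for some $t_h\in(t_1,t_2)$. Choose $t^-<t_h<t^+$ in $(t_1,t_2)$ so close together that, under $\Q u$, both $[t^-,t^+]$ and its translate by $\delta$ lie in $Y_u$. We have $D(t^-)<h<D(t^+)$, and $f$ converges to $\psi$ at the four points $t^\pm$, $t^\pm+\delta$. Hence, under $\Q u$, the function $f(t+\delta,u)-f(t,u)$ is continuous on $[t^-,t^+]$, is less than $h$ at $t^-$, and is greater than $h$ at $t^+$. It therefore takes the value $h$ at some $t$. For $z=f(t,u)$ we get $(x,z,\delta,h,u)\in\Omega$ and $|z-g(x)|<2\eta$. This proves the claim and the lemma.
\end{proof}

\begin{lem}\label{lemCovered}
Every thin set is covered.
\end{lem}

\begin{proof}
Let $K$ be thin. By Lemma \ref{lemNormal}, we can write $K=\{x\mid\Q u\ (x,u)\in Y\}$, where $Y=\{\varphi\leq0\}$ and $\varphi$ is basic. On any open box around a point of $\bd Y$, the function $\varphi$ takes the value $0$ and some positive value, and hence all sufficiently small positive values. So $\bd Y$ lies in the limit along $\Q^0z$ of the graph $z=\varphi(x,u)$. By Lemmas \ref{lemMin} and \ref{lemCovLim}, the set $\bd Y$ is covered, and therefore so is its limit along $\Q u$. Since $K$ has empty interior, Lemma \ref{lemLim}(1) gives $K\subseteq\lim(\bd Y)$.
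\end{proof}

The tail quantifiers obtained in this way can be arbitrarily long, and the next lemma removes them. The idea is that a family with $k$ parameters has at most $k$ degrees of freedom, and that this persists in the limit (compare \cite{VdD05}). We use up as many degrees of freedom as possible by prescribing finitely many points of $K$. After that, prescribing another point of $K$ costs nothing, and only a thin set of points can have this property.

\begin{lem}\label{lemCount}
Every thin set $K\subseteq R^m$ is contained in a thin $\Sigma_3$-set.
\end{lem}

\begin{proof}
For a fixed formula, it is a first-order condition on its parameters that it defines a thin set containing $K$. So we may pass to an elementary extension and assume that $\R$ is $\aleph_1$-saturated. We may also assume that $m\geq1$. By Lemma \ref{lemCovered}, $K\subseteq\lim A$ for some thin existential $A\subseteq R^m\times R^k$.

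Let $Z_N$ be the sets associated with $A$ in Lemma \ref{lemZ}. The condition $\dist(x,A_u)<\eta$ is existential, so by Lemma \ref{lemDim} every $Z_N$ is $\Pi_2$, whatever the value of $k$. For a tuple $\sigma$ of $s$ points of $R^m$, put
\[
Z_N(\sigma)=\{\tau\in(R^m)^N\mid(\sigma,\tau)\in Z_{s+N}\}\subseteq Z_N.
\]
If the points of $\sigma$ lie in $K$, define
\[
e(\sigma)=\max_{N\geq0}\big(\dim Z_N(\sigma)-N(m-1)\big).
\]
By Lemma \ref{lemZ}, every term is at most $k$, and the term with $N=0$ equals $0$. Thus $e(\sigma)\in\{0,\dots,k\}$. Fix a finite tuple $\sigma$ of points of $K$ for which $e:=e(\sigma)$ is least. For $N\geq 0$, let
\[
P_N=\{x\in R^m\mid\dim Z_N(\sigma,x)\geq N(m-1)+e\}.
\]
By Lemma \ref{lemDim}, each $P_N$ is $\Sigma_3$. Each $P_N$ is thin, since otherwise the fibre formula would give
\[
\dim Z_{N+1}(\sigma)\geq m+N(m-1)+e=(N+1)(m-1)+e+1,
\]
contrary to $e(\sigma)=e$. If $x\in K$, then $e(\sigma,x)\geq e$ by minimality, so $x\in P_N$ for some $N$. By saturation, finitely many of the $P_N$ cover $K$. Their union is the required set.
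\end{proof}

Lemma \ref{lemGab}, applied to the collection of $\Sigma_3$-sets, now shows that every definable set is $\Sigma_3$. Lemma \ref{lemPar} gives the rest of Theorem \ref{thmMain}. \hfill$\square$

\section{Proofs of Theorems 2 and 3}

\begin{proof}[Proof of Theorem \ref{thmArity}]
Let $X\subseteq R^n$, with $n\leq r$, be a primitive relation other than $<$, or the graph of a discontinuous primitive function. Define closed sets
\[
C_0=R^n,\qquad D_j=\cl(C_j\cap X),\qquad C_{j+1}=D_j\cap\cl(C_j\setminus X).
\]
Every point of $C_{j+1}$ lies in $\cl(E)\setminus E$ for $E=C_j\cap X$ or for $E=C_j\setminus X$. So the dimension of $C_j$ drops at each step until the set is empty, and $C_{n+1}=\emptyset$. A point of $C_j\setminus C_{j+1}$ belongs to $X$ exactly when it belongs to $D_j$. Hence
\[
X=\bigcup_{j\leq n}(D_j\setminus C_{j+1}).
\]
By induction, $C_j$ is $\Pi_{2j}$ and $D_j$ is $\Pi_{2j+2}$.

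Form a structure $\R'$ by replacing each such primitive by the functions $\dist(\cdot,E)$, where $E$ ranges over the non-empty sets among the corresponding $C_j$ and $D_j$. Then $\R'$ has continuous primitives and the same definable sets as $\R$. The graph of $\dist(\cdot,E)$ is defined by
\[
\exists y\in E\ (|x-y|=z)\ \wedge\ \forall y\in E\ (|x-y|\geq z),
\]
so it is $\Sigma_{2r+4}$ in $\R$. After introducing variables for the values of subterms, we see that every existential set of $\R'$ is $\Sigma_{2r+4}$ in $\R$. So every $\Sigma_3$-set of $\R'$ is $\Sigma_{2r+6}$ in $\R$. Now apply Theorem \ref{thmMain} to $\R'$ and Lemma \ref{lemPar} to $\R$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Take $r$ larger than all arities in $\L$, and let $k=2r+8$. Parts (1) and (2) follow from Theorem \ref{thmArity} and \cite{KPS}. For (3), a complete theory is computable from any set of axioms for it, by searching for proofs. The same search finds a $\Sigma_k$-equivalent of any given formula. Finally, satisfaction of $\Sigma_k$-formulas in a computable structure is computable from $0^{(k)}$.
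\end{proof}

\begin{proof}[Proof of Theorem \ref{thmGrowth}]
Call a definable set $X$ \textit{located} if $\{(x,\rho)\mid\dist(x,X)<\rho\}$ is existential. Existential sets are located. The property is preserved by finite unions, products, permutations of coordinates, projections and closures.

\begin{clm}
If $X$ and $X'$ are closed and located, then $X\cap X'$ is located.
\end{clm}

We may assume that $X\cap X'\neq\emptyset$. For $s>0$, the function $\max(\dist(y,X),\dist(y,X'))$ is continuous and positive on the closed bounded set
\[
\{y\mid|y|\leq s,\ \dist(y,X\cap X')\geq1/s\}.
\]
So it has a positive lower bound $\varepsilon(s)$ there, which we may take to be definable in $s$. Choose a term $\tau$ and $s_0>0$ such that $\tau(s)>1/\varepsilon(s)$ for $s>s_0$. Then $\dist(x,X\cap X')<\rho$ if and only if there are $s>s_0$ and $y$ with
\[
|y|\leq s,\qquad\dist(y,X)<\frac1{\tau(s)},\qquad\dist(y,X')<\frac1{\tau(s)},\qquad|x-y|+\frac1s<\rho.
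\]
This is an existential condition, which proves the claim.

Let $\PP$ be the collection of coordinate projections of closed located sets. Its members are located, so $\PP$ is closed under taking closures. By the claim, it has the closure properties required in Lemma \ref{lemGab}. It contains all existential sets, because over a real closed field each of them is a projection of the zero set of a term.

Let $K$ be thin, and use Lemma \ref{lemCovered} to find a thin existential $A\subseteq R^m\times R^k$ with $K\subseteq\lim A$. Replacing $u_i$ by $1/u_i$ where necessary, we may assume that the tail quantifier uses only $\Q^0$. If $k>0$, put
\[
A'=\{(x,u_1,\dots,u_{k-1})\mid(x,u_1,\dots,u_{k-1},0)\in\cl(A\cap\{u_k>0\})\}.
\]
Then $A'\in\PP$, and $A'$ is thin by the inequality $\dim(\cl E\setminus E)<\dim E$. If $\Q^0u_k\ \dist(x,A_u)<\eta$, then a definable choice of witnesses converges, as $u_k\to0$, to a point of $A'_{u_1,\dots,u_{k-1}}$ at distance at most $\eta$ from $x$. Thus $\lim A\subseteq\lim A'$. After $k$ such steps and one more closure, we have a thin member of $\PP$ containing $K$. By Lemma \ref{lemGab}, every definable set is in $\PP$, and so is located.

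Now let $U\subsetneq R^m$ be definable and open, and let $\Gamma$ be the graph of the $1$-Lipschitz function $\dist(\cdot,R^m\setminus U)$. Then
\[
x\in U\quad\Longleftrightarrow\quad\exists z>0\ \ \dist\big((x,2z),\Gamma\big)<z,
\]
so $U$ is existential. The last assertion follows because cells are locally closed.
\end{proof}

\section{Proof of Theorem 4}

We build $H_n$ from $n-1$ generic functions, in such a way that each can only be detected on the graphs of the earlier ones. Functions made generic by transversality have been used in o-minimality in \cite{Gri,LeGal10}. The alternating chains of embeddings below go back to Keisler \cite{Kei}.

For $y\in\RR^d$, let $\hat y$ have coordinates $y_i/\sqrt{1+y_i^2}$. For $1\leq j<n$ we will choose
\[
F_{n,j}:\RR^{n-j}\to\RR,\qquad F_{n,j}(y)=\sum_\alpha c_{n,j,\alpha}\,\hat y^\alpha,\qquad|c_{n,j,\alpha}|\leq2^{-(\alpha_1+\cdots+\alpha_{n-j})}.
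\]
These functions are analytic, and they are definable in the polynomially bounded o-minimal structure $\RR_{\mathrm{an}}$ \cite{VdD86}. Let $\L_j$ be the language of ordered rings together with all $F_{n,i}$ for which $i\leq j$. We require the following for each $j\geq1$.

\begin{quote}
$(G_j)$ Let $n_1,\dots,n_s>j$. Let $V\subseteq\RR^d$ be open, and let $y^i:V\to\RR^{n_i-j}$ and $z^i:V\to\RR$ be of class $C^{d+1}$, all $\L_{j-1}$-definable without parameters. Suppose that for each $a\in V$ the pairs $(n_i,y^i(a))$ are distinct. Then the map $E=(z^i-F_{n_i,j}\circ y^i)_{i\leq s}$ has derivative of rank $s$ at each of its zeros.
\end{quote}

To achieve this, suppose that the functions in $\L_{j-1}$ have been chosen, and choose the coefficients $c_{n,j,\alpha}$ independently and uniformly at random in their intervals. Consider one instance of $(G_j)$. Polynomials of degree less than $s$ interpolate arbitrary values at $s$ distinct points. So, with the higher coefficients fixed, $E$ is a submersion as a function of $a$ and the finitely many relevant coefficients of degree less than $s$. By parametric transversality (Sard's theorem), the instance holds for all values of these coefficients outside a null set. The set of coefficient sequences for which it fails is $\sigma$-compact, so by Fubini's theorem it has probability zero. There are only countably many instances, so a suitable choice exists.

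For $x\in\RR^n$, put $e_{n,j}(x)=x_j-F_{n,j}(x_{j+1},\dots,x_n)$, and define
\[
H_n=\{x\in\RR^n\mid(e_{n,1}(x),\dots,e_{n,n-1}(x))\text{ is lexicographically negative}\}.
\]
Then $F_{n,1}(y)=\sup\{x_1\mid(x_1,y)\in H_n\}$. Substituting $x_1=F_{n,1}(y)$ and repeating, we see that every $F_{n,j}$ is definable from $H_n$. Let $\L_H$ be the language of ordered rings together with all $H_n$. We will show that the graph of $F_{n,j}$ is not $\Sigma_j$ in $\L_H$. The case $j=n-1$ is the theorem.

Let $T$ be the theory of the real field with all the $F_{n,j}$ and $H_n$.

\begin{lem}\label{lemPerturb}
Let $j\geq1$ and $\M\preceq\N\models T$. Let a sign $\epsilon(n,y)\in\{-1,0,1\}$ be given for each $n>j$ and $y\in N^{n-j}\setminus M^{n-j}$. Then there are $\N^*\succeq\N$ and an $\L_{j-1}$-elementary map $\sigma:N\to N^*$, fixing $M$ pointwise, such that for all $n>j$, $y\in N^{n-j}$ and $z\in N$,
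\[
\sgn\big(\sigma z-F_{n,j}(\sigma y)\big)=
\begin{cases}
\epsilon(n,y)&\text{if }z=F_{n,j}(y)\text{ and }y\notin M^{n-j},\\
\sgn\big(z-F_{n,j}(y)\big)&\text{otherwise.}
\end{cases}
\]
\end{lem}

\begin{proof}
By compactness, it suffices to meet finitely many requirements inside $\N$. They concern a finite tuple $b$. Its entries in $M$ must stay fixed. It must continue to satisfy an $\L_{j-1}$-formula $\theta$ and finitely many strict inequalities between continuous functions. Finally, signs are prescribed for $s$ distinct pairs $(n_i,y^i)$, where $y^i$ is not a tuple from $M$, and both $y^i$ and $z^i=F_{n_i,j}(y^i)$ occur in $b$. We may assume that $s\geq1$.

In the pregeometry of $\L_{j-1}$-definable closure, let $c$ be a basis for the entries of $b$ in $M$, and extend it to a basis $(c,a)$ for $b$. Then $b=\beta(c,a)$ for a map $\beta$ on an open set $V$, both $\L_{j-1}$-definable without parameters. We take the components giving the entries in $M$ to depend only on the variables for $c$. Since $(c,a)$ is independent, we can shrink $V$ so that $\beta$ has any prescribed finite degree of smoothness and all its values satisfy $\theta$. Regard $y^i$ and $z^i$ as components of $\beta$, and put $E=(z^i-F_{n_i,j}\circ y^i)_{i\leq s}$. Thus $E(c,a)=0$.

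We claim that $\partial E/\partial a$ has rank $s$ at $(c,a)$. Suppose not, and let $l$ be the length of $c$. We choose successively tuples $a_0,\dots,a_l$ from $M$ such that $(c,a_t)\in V$, $E(c,a_t)=0$, the rank of $\partial E/\partial a$ at $(c,a_t)$ is less than $s$, and all the pairs $(n_i,y^i(c,a_t))$ are distinct. This is possible because $\M\preceq\N$: at each stage $a$ itself meets the conditions, as no $y^i(c,a)$ is a tuple from $M$. Now consider the map
\[
(c',a_0',\dots,a_l')\longmapsto\big(E(c',a_0'),\dots,E(c',a_l')\big)
\]
on the open set where all these pairs are distinct. Each instance of $(G_j)$ is first-order and so holds in $\M$. Hence the derivative at $(c,a_0,\dots,a_l)$ has rank $(l+1)s$. But its rank is at most $l+(l+1)(s-1)=(l+1)s-1$. This proves the claim.

By the implicit function theorem, which transfers from $\RR$ to $\N$, there are $a'$ arbitrarily close to $a$ such that the components of $E(c,a')$ have the prescribed signs. If $a'$ is close enough to $a$, then $\beta(c,a')$ meets all the requirements.
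\end{proof}

Call a map between models of $T$ a \textit{$j$-embedding} if it is both $\L_j$-elementary and an $\L_H$-embedding.

\begin{lem}\label{lemSandwich}
Let $j\geq1$ and let $f:\M\to\N$ be a $j$-embedding. Then there are $\M^*\succeq\M$ and a $(j-1)$-embedding $h:\N\to\M^*$ such that $h\circ f$ is the inclusion. Moreover, $h(F_{n,j}(y))\neq F_{n,j}(h(y))$ whenever $n>j$ and $y\in N^{n-j}$ is not a tuple from $f(M)$.
\end{lem}

\begin{proof}
Since $f$ is $\L_j$-elementary, compactness gives $\M'\succeq\M$ and an $\L_j$-elementary map $g:N\to M'$ such that $g\circ f$ is the inclusion. For $n>j$ and $y\in N^{n-j}$, let $x(n,y)\in N^n$ be the unique point which ends in $y$ and satisfies $e_{n,1}=\cdots=e_{n,j}=0$. If $y$ is not from $f(M)$, then $gy$ is not from $M$, and we set
\[
\epsilon(n,gy)=\begin{cases}-1&\text{if }\N\models H_n(x(n,y)),\\ 1&\text{otherwise.}\end{cases}
\]
Extend $\epsilon$ arbitrarily, and apply Lemma \ref{lemPerturb} to $\M\preceq\M'$ to get $\sigma:M'\to M^*$. Put $h=\sigma\circ g$. The only assertion left to check is that $h$ preserves each $H_n$ and its complement.

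For $n\leq j$ this holds because $H_n$ is $\L_{j-1}$-definable. Let $n>j$ and $x\in N^n$. The map $h$ preserves the signs of $e_{n,i}(x)$ for $i<j$, and also the sign of $e_{n,j}(x)$ if that is non-zero. So we may assume that $x=x(n,y)$ for some $y$. If $y$ is from $f(M)$, then so is $x$, and we are done because $f$ and $h\circ f$ are both $\L_H$-embeddings. Otherwise the first non-zero entry of $(e_{n,i}(hx))_i$ is the $j$-th. By the choice of $\epsilon$, it is negative exactly when $\N\models H_n(x)$.
\end{proof}

It follows by induction on $j$ that every $j$-embedding preserves the truth of $\Sigma_{j+1}$-formulas of $\L_H$. For $j=0$ this is true of any embedding. For $j\geq1$, take $f$ and $h$ as in Lemma \ref{lemSandwich}. Since $h$ preserves $\Sigma_j$-formulas and $h\circ f$ is elementary, $f$ preserves $\Pi_j$-formulas, and therefore also $\Sigma_{j+1}$-formulas.

Finally, apply Lemma \ref{lemSandwich} to the inclusion of $\RR$ in a proper elementary extension. The resulting map $h$ goes between elementary extensions of $\RR$, fixes $\RR$, and preserves $\Sigma_j$-formulas of $\L_H$. But it moves a point of the graph of $F_{n,j}$ off that graph. So no $\Sigma_j$-formula of $\L_H$ with real parameters defines the graph, and Theorem \ref{thmSharp} is proved. \hfill$\square$

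\medskip
\noindent\textbf{Note:} The same method shows that Theorem \ref{thmGrowth} cannot be improved to model completeness. In place of the family $(F_{n,1})_n$, take the pair $(F,F')$, where $F$ is a random one-variable function of the above form and $F'$ is its derivative. Condition $(G_1)$ holds almost surely for this pair, by Hermite interpolation in degree less than $2s$. So the proof of Lemma \ref{lemPerturb} applies with $M=\RR$ and $\N$ a proper extension. Prescribe the sign $0$ for $F$ and the sign $1$ for $F'$. The resulting ordered field embedding fixes $\RR$ and commutes with $F$, but not with $F'$. Hence the graph of $F'$ is not existential in the polynomially bounded structure $(\RR,+,-,\times,0,1,<,F)$.

\end{document}
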